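\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}

\title{Quasi-isometric rigidity of hyperbolic mapping tori of free group automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group quasi-isometric to a hyperbolic
mapping torus $M_\phi=F\rtimes_\phi\ZZ$ is virtually such a mapping torus, and
that the quasi-isometry group of $M_\phi$ is locally compact when $M_\phi$ does
not split over $\ZZ$.
\end{abstract}

\section*{Introduction}

For an automorphism $\phi$ of a free group $F$ of finite rank at least two,
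write $M_\phi=F\rtimes_\phi\ZZ$. This group is word-hyperbolic exactly when
$\phi$ is atoroidal \cite{Br1}. Brinkmann \cite{Br2} determined when $M_\phi$
splits over $\ZZ$. If a hyperbolic $M_\phi$ has no such splitting, then its
boundary is the Menger curve \cite{KK,AHS}, so the topology of the boundary has
nothing more to say about its large-scale geometry.

M.~Kapovich \cite[Section 4]{Ka} asked whether the class of hyperbolic mapping
tori is quasi-isometrically rigid. Nguyen \cite{Ng} has shown that rigidity
fails without hyperbolicity, and records the hyperbolic case as open.

The main result of this paper answers the question, with no irreducibility
assumption on $\phi$ (Theorem~\ref{main}): \emph{every finitely generated group
quasi-isometric to a hyperbolic $M_\phi$ has a subgroup of finite index of the
form $M_\psi$.} Moreover, if $M_\phi$ does not split over $\ZZ$, then its
quasi-isometry group is totally disconnected and locally compact, and every
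group quasi-isometric to $M_\phi$ is a cocompact lattice in it, up to a finite
kernel. We prove this second statement for all one-ended hyperbolic groups whose
boundary has no local cut points, has topological dimension one, and has
conformal dimension at most two (Theorem~\ref{uniform}).

The closest earlier results are those of Bourdon and Pajot \cite{BP} and Xie
\cite{Xi} for Fuchsian buildings, which rely on a Loewner metric on the
boundary. We do not have such a metric. Instead, we show that quasisymmetries
with unbounded distortion degenerate to functions whose level sets have no small
components, and that two translates of such a function force the boundary to
contain a piece of the plane.

We need the following theorem of Hagen and Wise. If a hyperbolic group acts
geometrically on a graph, a \emph{wall} is a partition of the vertices into two
parts, together with a quasiconvex subgroup $K$ that preserves both parts and
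has finitely many orbits of edges between them. The wall \emph{separates} two
boundary points if they lie outside the limit set of $K$ and on opposite sides.

\begin{thm}[\cite{HW}]\label{hw}
A hyperbolic $M_\phi$ acts freely and cocompactly on a CAT(0) cube complex. Any
two distinct points of its boundary are separated by a wall whose group $K$ is
free.
\end{thm}

The second assertion is what their construction gives on the way to the first:
each of their walls is at bounded distance from an invariant quasiconvex tree,
which they call its approximation.

Section~\ref{confsec} bounds the conformal dimension of the boundary of
$M_\phi$. Section~\ref{ruledsec} studies the limiting functions, and
Section~\ref{qisec} contains the statement and proof of the main result. The
examples in Section~\ref{exsec} show the limits of the conclusions.

Throughout, $C$ denotes a large constant that may change from line to line,
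$a\asymp b$ means $a/C\le b\le Ca$, and $\lambda B$ is the ball with the same
center as $B$ and $\lambda$ times the radius.

\section{The conformal dimension of the boundary}\label{confsec}

In this section $G=M_\phi$ is hyperbolic, $Z=\partial_\infty G$, and $X$ is the
universal cover of the standard presentation complex of $G$. The complex $X$ is
contractible, so every $1$-cycle has a unique filling. The (Ahlfors regular)
\emph{conformal dimension} of $Z$ is the infimum of the numbers $P$ for which
some Ahlfors $P$-regular metric on $Z$ is quasisymmetric to a visual metric. We
show that it is at most two.

\subsection{Two inequalities for $2$-chains}

The first lemma uses commutators of finite rank in the manner of Linnell
\cite{Li}; see \cite{BMM} for related estimates.

\begin{lem}\label{kernel}
There is a constant $C_0$ such that for every $\epsilon>0$ there are $R\ge1$ and
a $G$-invariant function $r\ge0$ on pairs of $2$-cells, vanishing on pairs at
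distance greater than $R$, with the following properties.
\begin{enumerate}
\item If $\partial c$ vanishes within distance $R$ of $\sigma$, then
$|c(\sigma)|\le\sum_\tau r(\sigma,\tau)|c(\tau)|$.
\item $\sum_\tau r(\sigma,\tau)^2\le\epsilon$ and
$\sum_\tau(1+\dist(\sigma,\tau))\,r(\sigma,\tau)^2\le C_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta$ be $\partial^*\partial$ on square-summable $2$-chains, scaled to
have norm one. It is injective because mapping tori are $\ell^2$-acyclic
\cite{Lu}. Hence the positive contractions
\[
A_\theta=(1-\theta)\bigl(1-\theta(1-\Delta)\bigr)^{-1}
=(1-\theta)\sum_{j\ge0}\theta^j(1-\Delta)^j
\]
tend strongly to $0$ as $\theta\to1$.

Map the $2$-cells equivariantly to vertices of the cube complex of
Theorem~\ref{hw}. Let $\chi$ be multiplication by the indicator function of a
halfspace, and let $K$ be the stabilizer of the halfspace. The commutator
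$[\Delta,\chi]$ is supported on finitely many $K$-orbits of cells. Since
$[A_\theta,\chi]$ is a multiple of $A_\theta[\Delta,\chi]A_\theta$, its von
Neumann rank over $K$ is bounded independently of $\theta$. Its norm is at most
$2$, so the $K$-trace of $|[A_\theta,\chi]|^2$ is bounded. This trace is the sum
of $A_\theta(\sigma,\tau)^2$ over the $K$-orbits of pairs separated by the
halfspace. Summing over the finitely many orbits of halfspaces gives
$\sum_\tau\dist(\sigma,\tau)A_\theta(\sigma,\tau)^2\le C$.

Fix $\theta$ close to $1$. The operator $(1-\Delta)^j$ has norm at most one and
propagation $O(j)$, so the series converges in both norms of (2). Truncate it
far out and normalize to obtain a polynomial in $\Delta$ with constant term $1$.
Let $r$ be the absolute value of its matrix.
\end{proof}

Let $d$ be an Ahlfors $P$-regular metric quasisymmetric to a visual metric. In
the rest of the section, constants may depend on $d$. The complex $X$ is
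quasi-isometric to the hyperbolic cone over $(Z,d)$ \cite{BS}. Thus each cell
$\sigma$ has a center $z_\sigma\in Z$ and a size $|\sigma|>0$, every pair (point,
scale) is represented up to bounded error by boundedly many cells, and, with
$D(\sigma,\tau)=d(z_\sigma,z_\tau)+|\sigma|+|\tau|$,
\[
1+\dist(\sigma,\tau)\asymp\log\frac{D(\sigma,\tau)^2}{|\sigma||\tau|}.
\]
Up to bounded error, a geodesic from $x$ to $y$ rises over $z_x$ to size
$D(x,y)$ and then descends over $z_y$. So it passes near $\sigma$ only if
$D(x,y)\ge|\sigma|/C$ and one of $D(x,\sigma)$, $D(y,\sigma)$ is at most
$C|\sigma|$. By thinness, the filling of a geodesic triangle has bounded
coefficients and is supported near the sides.

Fix a large constant $\Lambda$, let $B_\sigma=B(z_\sigma,\Lambda|\sigma|)$, and
write $\tau\preceq\sigma$ if
$d(z_\sigma,z_\tau)+\Lambda|\tau|\le\Lambda|\sigma|$.

\begin{lem}\label{length}
Let $t>0$ be small, and let $c$ be a finite integral $2$-chain with
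$|c(\sigma)|\ge k>0$. Suppose that $\partial c$ vanishes on all edges $e$ with
$D(e,\sigma)\le\Lambda|\sigma|$ and $|e|\ge t|\sigma|/C$. Then
\[
\sum_\tau\min\{|c(\tau)|,k\}\ge\frac{k}{Ct},
\]
where the sum is over the $2$-cells with $|\tau|\asymp t|\sigma|$,
$z_\tau\in\frac12B_\sigma$ and $|c(\tau)|\ge t^{P+1}k$.
\end{lem}

\begin{proof}
Let $c^+$ be the restriction of $c$ to cells of size at least $t|\sigma|$. In the
region $D(\cdot,\sigma)\le\Lambda|\sigma|$, the cycle $\partial c^+$ is supported
on edges of size $\asymp t|\sigma|$. Write it as a sum of loops without
cancellation. For a large constant $C_1$, call a subpath \emph{long} if it lies
in $\{D(\cdot,\sigma)\le3C_1|\sigma|\}$ and its centers form a set of diameter at
least $|\sigma|/2C_1$.

A loop with at most $m$ edge-disjoint long subpaths contributes at most $Cm$ to
$c(\sigma)$. Indeed, if $m=0$, then the loop is small or avoids
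$Y=\{D(\cdot,\sigma)\le C_1|\sigma|\}$, and coning it from one of its vertices
misses $\sigma$. Otherwise, cover its part in $Y$ by $O(m)$ subpaths of diameter
at most $|\sigma|/C_1$ and replace them by geodesics, which does not change the
coefficient at $\sigma$. Cone the resulting polygon from one of its vertices,
outside $Y$ if possible. Only $O(m)$ triangles pass near $\sigma$.

So there are at least $k/C$ long subpaths, and a definite proportion of them
start within $|\sigma|/10C_1$ of one point $z$. These cross each of $1/Ct$
disjoint shells about $z$ of width $Ct|\sigma|$. In each shell, the sum of
$|c(\tau)|$ over cells of size $\asymp t|\sigma|$ is therefore at least $k/C$.
Sum over the shells. The cells with $|c(\tau)|<t^{P+1}k$ contribute only $O(tk)$.
\end{proof}

\subsection{Random chains}

\begin{thm}\label{confdim}
The conformal dimension of $Z$ is at most two.
\end{thm}

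The proof occupies the rest of the section. A larger conformal dimension gives a
well spread random curve. We follow it to small scales until we reach a cell at
which its filling violates Lemma~\ref{kernel}.

Suppose that the conformal dimension is $P_0>2$, and for the moment let
$q=P_0/(P_0-1)<2$. Choose $\alpha<\beta<1$ close to $1$, let $q_1=2/(2-\alpha)$
be the exponent conjugate to $2/\alpha$, and choose $\eta>0$ so small that
\begin{equation}\label{exponents}
\begin{gathered}
q+\eta<q_1,\qquad \alpha(q+\eta)<\beta q-\eta,\\
\beta q+\eta<\alpha q_1,\qquad \eta<(1-\beta)q.
\end{gathered}
\end{equation}
Let $\delta=\alpha/12$. Now choose $p<P_0$ and the $P$-regular metric $d$, with
$p$ and $P$ so close to $P_0$ that \eqref{exponents} holds for $q=p/(p-1)$ and
$(q-1)(P-p)<\eta\delta/20$.

The conformal dimension is the critical exponent of the combinatorial modulus of
annuli \cite{Ca}. So there are balls $B(z,r_0)$ and scales $b$, with $b/r_0$
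arbitrarily small, for which the chains of neighboring points of a $b$-net that
join $B(z,r_0)$ to the complement of $B(z,2r_0)$ have $p$-modulus at least $1/C$.
By the minimax theorem, there is a probability measure $a$ on the simple chains
$\gamma$ of this kind such that the measure
\[
\nu_a=\sum_x a\{\gamma:x\in\gamma\}^q\,\delta_x
\]
has total mass at most $C$. Turn $\gamma$ into an edge path of size $\asymp b$,
close it up with a geodesic, and let $c=c_\gamma$ be the filling.

Fix a small $\lambda>0$. Take the coboundary of the indicator function of the
vertices centered in $B(z,3r_0/2)$, and restrict it to edges of size less than
$\lambda r_0$. This cochain has value $\pm1$ on $\partial c$. Its coboundary is
supported on boundedly many cells, of size $\asymp\lambda r_0$ and centered near
the sphere of radius $3r_0/2$. After conditioning $a$ on an event of probability
at least $1/C$, we may assume that $c(\sigma_*)\ne0$ almost surely for one such
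cell $\sigma_*$. The closing geodesic avoids
$\{D(\cdot,\sigma_*)\le2\Lambda|\sigma_*|\}$, so in this region $\partial c$
vanishes on edges of size at least $Cb$.

A \emph{state} is a triple $s=(\sigma,k,a)$, where $\sigma\preceq\sigma_*$,
$|\sigma|\ge b$, $k\ge1$, and $a$ is any probability measure on the chains with
$|c(\sigma)|\ge k$ almost surely. Let
\[
\Psi(s)=k^{-\beta q}\nu_a(B_\sigma).
\]
Coning from an endpoint shows that
$|c_\gamma(\sigma)|\le C\,\#(\gamma\cap B_\sigma)$. So $\Psi(s)$ has a positive
lower bound that depends only on $|\sigma|/b$. As $b/r_0\to0$ along a
subsequence, either $\inf\Psi$ stays bounded away from zero, or the minimizing
states have $|\sigma|/b\to\infty$. In both cases there are a constant $C_2$ and
states $s_0=(\sigma_0,k_0,a_0)$, with $|\sigma_0|/b$ arbitrarily large, such that
\begin{equation}\label{floor}
\Psi(s)\ge\Psi(s_0)/C_2\quad\text{for all states }s.
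\end{equation}

Let $R\ge1$ be a number to be chosen later. If $\sigma'\preceq\sigma$, put
\[
\ell(s,s')=\log\max\frac{a'}{a}+\Bigl|\log\frac{k'}{k}\Bigr|
+\frac1R\log\frac{|\sigma|}{|\sigma'|}.
\]
Call $s$ \emph{stable} if $\Psi(s')e^{\eta\ell(s,s')}\ge\Psi(s)$ for all such
$s'$. The states form a compact set and $\ell$ satisfies the triangle inequality.
Hence, for any $s$, a minimizer of $\Psi(s')e^{\eta\ell(s,s')}$ exists and is
stable.

\begin{lem}\label{stable}
Let $s=(\sigma,k,a)$ be stable, let $h\ge0$, and put
$\varphi_s(\rho)=\EE_a(|c(\rho)|/k)^\alpha$. On the set of cells
$\rho\preceq\sigma$ with $|\rho|\ge\max\{e^{-hR}|\sigma|,Cb\}$ we have
$\|\varphi_s\|_{q_1}\le Ce^h$, where $C$ does not depend on $R$.
\end{lem}

\begin{proof}
For $x$ with $xk\in\{1,2,4,\dots\}$, let $\pi_x(\rho)=a\{|c(\rho)|\ge xk\}$.
Suppose that $\pi_x(\rho)\ge\pi$. Lemma~\ref{length}, with $t$ a small constant,
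and the pigeonhole principle give cells $\rho_1,\rho_2\preceq\rho$ of size
$\asymp|\rho|$ whose balls are at least $|\rho|/C$ apart, with
$a\{|c(\rho_i)|\ge xk/C\}\ge\pi/C$. Condition on these events and take
$k'=\max\{1,xk/C\}$. Stability gives
\[
\frac{\nu_a(B_{\rho_i})}{\nu_a(B_\sigma)}\ge
y:=C^{-1}e^{-h}\pi^{q+\eta}x^{\beta q}e^{-\eta|\log x|}.
\]

There are at most $C/y$ such cells $\rho$. To see this, sample
$\lceil2/y\rceil$ points of $B_\sigma$ independently according to $\nu_a$. With
probability at least $1/C$, both $B_{\rho_1}$ and $B_{\rho_2}$ contain a sample
point. Take nested maximal $2^{-j}$-separated subsets of the sample. If both
balls are hit, then some sample point within $C|\rho|$ of $z_\rho$ first enters
these subsets at a scale $2^{-j}\asymp|\rho|$. Each sample point accounts for
boundedly many cells in this way, which proves the bound.

Since $q+\eta<q_1$ and $\pi_x\le1$, it follows that
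\[
\|\pi_x\|_{q_1}\le
\begin{cases}
Ce^hx^{-(\beta q-\eta)/(q+\eta)}&\text{if }x\ge1,\\
Ce^hx^{-(\beta q+\eta)/q_1}&\text{if }x\le1.
\end{cases}
\]
Finally $\varphi_s\le2\sum_xx^\alpha\pi_x$, and the resulting series converges by
\eqref{exponents}.
\end{proof}

\subsection{Descent to small scales}

Let $t=e^{-T}$ with $T$ large. Constants that depend on $T$ are written $C_T$. We
define a Markov chain of states $s_0,s_1,\dots,s_N$. The passage from
$s_i=(\sigma,k,a)$ to $s_{i+1}$ has two steps.

First, Lemma~\ref{length} gives each $\gamma$ in the support of $a$ a
probability measure $m_\gamma$ on pairs $(\tau,k')$ with
$m_\gamma(\tau,k')\le Ctk'/k$. Here $\tau$ is as in that lemma, and $k'$ is the
largest power of two not exceeding $\min\{|c_\gamma(\tau)|,k\}$. There are
$n_t\le CTt^{-P}$ possible pairs. Let $\pi=\EE_am_\gamma(\tau,k')$. Discard the
pairs with $\pi<1/2n_t$, pick one of the others with probability proportional to
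$\pi$, and let $s'=(\tau,k',am/\pi)$. Then
\[
\Psi(s')\le(Ct/\pi)^q(k'/k)^{(1-\beta)q}\,k^{-\beta q}\nu_a(B_\tau).
\]
The sum of $\nu_a(B_\tau)$ over all pairs is at most $CT\nu_a(B_\sigma)$, so
Jensen's inequality gives
\begin{equation}\label{jensen}
\EE\Bigl[\log\frac{\Psi(s')}{\Psi(s_i)}+(1-\beta)q\log\frac k{k'}\Bigr]
\le(q-1)(P-p)T+O(\log T).
\end{equation}

Second, write $s'=(\tau,k',a')$, and consider the compact set of stable states
$s''$ with $\Psi(s'')e^{\eta\ell(s',s'')}\le2^{q+\eta}\Psi(s')$. Among the
nonnegative combinations of their measures that are dominated by $a'$, take one
of maximal mass. This mass is at least $1/2$. Otherwise the normalized remainder
$\tilde a$ would be at most $2a'$, and we could add a small multiple of the
stable minimizer for $(\tau,k',\tilde a)$. Pick $s_{i+1}$ with probability
proportional to its coefficient in this combination.

Let $\kappa_i=\log(k/k')+\ell(s',s_{i+1})$. The construction gives
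\begin{gather}
a_{i+1}\le C_Te^{\kappa_i}a_i,\qquad k_i\le e^{\kappa_i}k_{i+1},\qquad
|\sigma_i|\le C_Te^{R\kappa_i}|\sigma_{i+1}|,\label{cost}\\
\EE[a_{i+1}\mid s_i]\le4a_i,\qquad
\EE[a_{i+1}1_{\{w\in B_{\sigma_{i+1}}\}}\mid s_i]\le Ct\,a_i
\quad(w\in Z).\label{spread}
\end{gather}
Also, $\sigma_{i+1}$ has size at most $Ct|\sigma_i|$ and is centered in
$\frac23B_{\sigma_i}$. The first step multiplies $\Psi$ by at most $C_T$, so
\eqref{floor} bounds $\sum\kappa_i$ in terms of $N$ and $T$. Hence all the
$\sigma_i$ stay far above the scale $b$ if $|\sigma_0|/b$ is large enough.

For large $T$ and $N$, \eqref{jensen} and \eqref{floor} imply
$\EE\sum\kappa_i\le\delta TN/8$. Call $n$ \emph{good} if
$\kappa_i+\dots+\kappa_{n-1}\le\delta T(n-i)$ for all $i<n$. The indices that are
not good are covered by disjoint intervals on which this inequality fails, so
there are at most $\sum\kappa_i/\delta T$ of them. Hence, for some $n>N/2$, the
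event $\mathcal G$ that $n$ is good has probability at least $3/4$.

Now take $r$ and $R$ from Lemma~\ref{kernel}. If $N$ is large, all cells within
distance $R$ of $\sigma_n$ are $\preceq\sigma_1$. Since $\alpha<1$, that lemma
gives
\begin{equation}\label{test}
\frac34\le\EE\Bigl[1_{\mathcal G}\sum_\rho r(\sigma_n,\rho)^\alpha
\varphi_{s_n}(\rho)\Bigr].
\end{equation}
Let $E_i$ be the contribution of those $\rho$ for which $i$ is the largest index
in $[1,n]$ with $\rho\preceq\sigma_i$. We estimate it in two ways.

If $n-i\le S$, then on $\mathcal G$ the quantities in \eqref{cost} are bounded in
terms of $S$ and $T$. Lemma~\ref{stable} and H\"older's inequality give
$E_i\le C_{S,T}\,\epsilon^{\alpha/2}$.

If $j=n-i-1\ge0$, condition on the process up to $s_{i+1}$, and put
$M(\tau,\rho)=\EE[1_{\mathcal G}1_{\{\sigma_n=\tau\}}\varphi_{s_n}(\rho)]$. By
\eqref{cost} and \eqref{spread}, with $\Theta=C_Te^{2\delta Tj}$,
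\[
M(\tau,\rho)\le\Theta\,(Ct)^j\varphi_{s_i}(\rho),\qquad
\sum_\tau M(\tau,\rho)\le\Theta\,4^j\varphi_{s_i}(\rho).
\]
For every pair that contributes to $E_i$, the geodesic from $\tau$ to $\rho$ has
length at most $R$ and passes near $\sigma_{i+1}$. In particular,
Lemma~\ref{stable} applies with $h\le C_T+\delta Tj$. As $1-1/q_1=\alpha/2$, on
these pairs we have
\[
\|M\|_{q_1}\le C_T\,(Ce^{3\delta T}t^{\alpha/2})^j\le C_T2^{-j}
\]
for large $T$. A $G$-orbit of pairs at distance $l$ contains at most $C(1+l)$
pairs whose geodesic passes near $\sigma_{i+1}$. So the sum of $r^2$ over the
contributing pairs is at most $CC_0$, and H\"older's inequality gives
$E_i\le C_T2^{-j}$.

Choose $T$, then $S$, then $\epsilon$ (which determines $R$), then $N$, and
finally $|\sigma_0|/b$. This makes $\sum E_i\le1/2$, contradicting \eqref{test}.
Theorem~\ref{confdim} follows. \qed

\section{Ruled functions}\label{ruledsec}

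In this section $G$ is any one-ended hyperbolic group whose boundary $Z$ has no
local cut points. A visual metric on $Z$ is Ahlfors $Q$-regular for some $Q$, and
it is linearly connected \cite{BK}. We replace it by the bi-Lipschitz equivalent
metric $d(x,y)$ given by the least diameter of a continuum containing $x$ and
$y$, so that balls are connected. By \cite{Ma}, $Z$ is \emph{annularly
connected}: each sphere of small radius $\rho$ about $x$ lies in a connected
subset of $B(x,C\rho)\setminus B(x,\rho/C)$.

For each ball $B(x,\rho)$ there is an element $g\in G$ with
\[
d(gy,gz)\asymp\frac{\rho\,d(y,z)}{(\rho+d(x,y))(\rho+d(x,z))}
\qquad(y,z\in Z).
\]
We call $g$ a \emph{zoom} for the ball. It sends the complement of $B(x,L\rho)$
to a set of diameter at most $C/L$.

A continuous function $v$ on a proper open subset $U\subset Z$ is \emph{ruled}
if, for every open $V$ with $\overline V\subset U$, every point of $V$ is joined
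to $\partial V$ by a continuum in $\overline V$ on which $v$ is constant. This
property is preserved by restriction, by homeomorphisms, and by locally uniform
limits. We say that $v$ has \emph{finite $p$-energy} if the sums
$\sum_z\osc(v,B(z,r))^p$ over $r$-separated subsets of any fixed compact subset
of $U$ stay bounded as $r\to0$. Our goal is the following.

\begin{prop}\label{plane}
Suppose that for every $p>2$ some ball carries a nonconstant ruled function of
finite $p$-energy. Then $Z$ contains a topological disk.
\end{prop}

Fix a maximal $r$-separated set $N_r\subset Z$ for each $r$, and let
\[
\mu_r(v)=\sum_{z\in N_r}\osc(v,B(z,r))^2\,\delta_z.
\]
The oscillation of a function on a connected set is at most the sum of its
oscillations on the members of a cover. We call this \emph{chaining}. It shows
that changing $r$ by a bounded factor, or composing with a bi-Lipschitz map,
changes local energies by a bounded factor.

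\subsection{Crossing translates}

Two ruled functions $v,u$ \emph{cross} if there are an open set $V$ with closure
in both domains, and a continuum $K\subset V$ on which $v$ is not constant, such
that $(v,u)(\partial V)$ is disjoint from $v(K)\times u(K)$. In this case $u$
varies by a definite amount along each level continuum of $v$ from $K$ to
$\partial V$. By Fubini's theorem, $(v,u)(\overline V)\subset\RR^2$ has positive
area. The area stays bounded below for ruled functions that are uniformly close
to $v$ and $u$ on $\overline V$.

\begin{lem}\label{cross}
Let $v$ be a nonconstant ruled function of finite $2$-energy on
$Z\setminus\{\omega\}$. Then $v$ and $v\circ g$ cross for some $g\in G$.
\end{lem}

\begin{proof}
Let $S$ be the set of points at which $v$ is not locally constant. Off $S$, the
function $v$ takes only countably many values. Hence it is nonconstant on every
nonempty relatively open subset of $S$. For a small constant $\lambda$, call a
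ball $B$ of radius $r$ \emph{split} if there are $y,y'\in S\cap3B$ such that
$v(B(y,\lambda r))$ and $v(B(y',\lambda r))$ are disjoint.

Suppose that $B$ is not split and $o=\osc(v,B)>0$. Take two values in $v(B)$ that
differ by more than $2o/3$ and are not taken off $S$. For each, take a level
continuum from $B$ to $\partial(2B)$. On one of the two continua, every point $y$
satisfies $\osc(v,B(y,\lambda r))\ge o/3$. Hence
$\mu_{\lambda r}(v)(3B)\ge o^2/C\lambda$. If $\lambda$ is small and no small ball
near some point of $S$ is split, then the local energy at least doubles from each
scale $r$ to the scale $\lambda r$, which is impossible.

The stabilizer of $\omega$ is virtually cyclic, so we can choose split balls
$B_n$ shrinking to a point of $S$ outside its limit set. Let $g_n$ be zooms for
$B_n$, and let $y_n,y_n'$ be the splitting points. After passing to a
subsequence, the points $g_ny_n$ and $g_ny_n'$ converge and the points
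$g_n\omega$ are distinct. For large $m\ne n$, the element $g=g_n^{-1}g_m$ sends
$y_m$ and $y_m'$ into the two balls that split $B_n$. So $u=v\circ g$ is
nonconstant on $S\setminus\{\omega'\}$, where $\omega'=g^{-1}\omega\ne\omega$.

It follows that some $x\in S$ satisfies $u(x)\ne u(\omega)$ and
$v(x)\ne v(\omega')$. Let $K$ be the closure of a small ball about $x$, and let
$V$ be the complement of small closed balls about $\omega$ and $\omega'$.
\end{proof}

\subsection{Energy controls oscillation}

Let $A=2Q+3$. For a measure $\mu$ and a ball $B=B(x,\rho)$, put
\[
\mu[B]=\int(1+d(x,z)/\rho)^{-A}\,d\mu(z).
\]

\begin{lem}\label{compact}
Let $B_k=B(x_k,\rho_k)$, let $L_k\to\infty$, and let $v_k$ be ruled on $2L_kB_k$
with $v_k(x_k)=0$. Suppose that there are measures $\mu_k$ with
$\mu_k[B_k]\le C$ such that
\[
\osc(v_k,B)^2\le C\mu_k[B]
\]
for all balls $B$ centered in $L_kB_k$ with radius in $[\rho_k/L_k,\rho_k/2]$.
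Let $g_k$ be zooms for $B_k$. Then a subsequence of $v_k\circ g_k^{-1}$
converges, locally uniformly off a point $\omega$, to a ruled function of finite
$2$-energy. The limit is nonconstant if $\osc(v_k,B_k)$ is bounded below.
\end{lem}

\begin{proof}
Rescale the metric so that $\rho_k=1$, and work at bounded distance from $x_k$.
Suppose that $\osc(v_k,B(y,s_0))\ge\epsilon$. For $s_0<s<1/2$, the function $v_k$
takes all the values of $v_k(B(y,s_0))$ on the sphere of radius $s$ about $y$. So
some ball $B$ of radius $\lambda s$ centered on this sphere has oscillation at
least $\epsilon\lambda^Q/C$. On the other hand,
\[
\mu_k[B]\le\mu_k\{s/2<d(y,\cdot)<2s\}+C\lambda^A.
\]
Since $A>2Q$, we can fix $\lambda$ so that each of these annuli with
$\lambda s\ge1/L_k$ has mass bounded below in terms of $\epsilon$. The total mass
is locally bounded, so for large $k$ the radius $s_0$ is bounded below. Chaining
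gives local boundedness, and the Arzel\`a--Ascoli argument applies. The point
$\omega$ is the limit of the sets $g_k(Z\setminus L_kB_k)$, and the sets $g_kB_k$
stay away from it. The energy bound follows by summing the hypothesis over a net,
because $A>Q$.
\end{proof}

\begin{lem}\label{monotone}
There is a constant $C$ such that $\osc(v,B)^2\le C\mu_r(v)(2B)$ whenever $v$ is
ruled on $3B$ and $r$ is at most the radius of $B$.
\end{lem}

\begin{proof}
Suppose not, and fix a large number $L$. Take $v$, $B$ and $r$ with
$\osc(v,B)=1$ such that $\mu=\mu_r(v)|_{2B}$ has very small mass. By chaining,
$r$ is very small compared with the radius $\rho$ of $B$, and some ball $B'$ of
radius $\rho/10L$ centered in $B$ satisfies
\begin{equation}\label{heavy}
\osc(v,B')^2>L\mu[B'].
\end{equation}
Whenever \eqref{heavy} holds for a ball centered in $LB'$ with radius at least
$r$ and at most half that of $B'$, replace $B'$ by this ball. The process stops
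at a ball $B'$ with $2LB'\subset2B$. If $\rho'$ is its radius, then
\eqref{heavy} and chaining show that $\rho'/r\to\infty$ as $L\to\infty$.

Normalize $v$ to have oscillation one on $B'$, and apply Lemma~\ref{compact} with
the measures $L\mu$ and with $L_k=\min\{L,\rho'/r\}$. We obtain ruled functions
$w_k$ converging to a nonconstant ruled function $w$ of finite $2$-energy on
$Z\setminus\{\omega\}$. By \eqref{heavy}, there are scales $r_k\to0$ such that
$\mu_{r_k}(w_k)\to0$ on compact sets.

By Lemma~\ref{cross}, $w$ crosses some $w\circ g$. So the area of
$(w_k,w_k\circ g)(\overline V)$ is bounded below. But this area is at most the
sum of the products of the two oscillations over a cover of $\overline V$ by
balls of the net $N_{r_k}$, and this sum tends to zero by the Cauchy--Schwarz
inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{plane}}

\noindent\emph{Step 1: A map to the plane.}
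Given a large $L$, choose $p>2$ with $L^{Q(1-2/p)}<2$, and let $v$ be a
nonconstant ruled function of finite $p$-energy. By H\"older's inequality,
$\mu_r(v)$ gives compact sets mass $O(r^{-Q(1-2/p)})$. Let $r_n=L^{-n}$. For a
large $n_0$, let $Y_{n_0}$ be a compact ball on which $v$ is nonconstant, and let
$Y_{n+1}$ be the $10Lr_n$-neighborhood of $Y_n$. For some $n\ge n_0$,
\[
\mu_{r_{n+1}}(v)(Y_{n+1})\le2\mu_{r_n}(v)(Y_n).
\]
Let $\mu=\mu_{r_{n+1}}(v)|_{Y_{n+1}}$. Averaging over $N_{r_n}\cap Y_n$, we find
a ball $B$ of radius $r_n$ with $\mu[B]\le C\osc(v,B)^2$ and $\osc(v,B)>0$. Let
$L\to\infty$. Lemmas~\ref{monotone} and~\ref{compact} give a nonconstant ruled
function of finite $2$-energy on the complement of a point.

Together with a crossing translate, it forms a map $\Phi$ to $\RR^2$ with ruled
coordinates such that $\Phi(\overline V)$ has positive area. Let $\mu$ be a weak
limit, near $\overline V$, of the sums of the measures $\mu_r$ of the two
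coordinates. By Lemma~\ref{monotone} and chaining, small balls satisfy
\begin{equation}\label{control}
\osc(\Phi,B)^2\le C\mu(2B),
\end{equation}
where $\osc$ now denotes the diameter of the image.

\medskip\noindent\emph{Step 2: Bounded density.}
By the maximal inequality, for large $\Lambda$ the set $E$ of points
$y\in\Phi(\overline V)$ with $\Phi_*\mu(B(y,r))\le\Lambda r^2$ for all $r$ has
positive area. By the Vitali covering lemma, the points $x$ with
$\osc(\Phi,B(x,\rho))\le\rho^Q$ for arbitrarily small $\rho$ have null image.
Choose $x\in\overline V$ outside this set such that $\Phi(x)$ is a density point
of $E$.

The ratio $\osc(\Phi,B(x,\rho))/\rho^{Q+1}$ tends to infinity as $\rho\to0$.
Taking record values, we find balls $B_k$ shrinking to $x$ such that, with
$o_k=\osc(\Phi,B_k)$, we have $\osc(\Phi,LB_k)\le2L^{Q+1}o_k$ for all $L\ge1$ up
to a fixed radius. Hence $\mu(LB_k)\le CL^{2Q+2}o_k^2$ and $\mu[B_k]\le Co_k^2$.
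Apply Lemma~\ref{compact} to the coordinates of $(\Phi-\Phi(x))/o_k$, and take a
weak limit of the zoomed measures $\mu/o_k^2$. We again call the limits $\Phi$
and $\mu$.

Now $\Phi\colon Z\setminus\{\omega\}\to\RR^2$ is nonconstant and has ruled
coordinates. On small balls, zooms are uniformly bi-Lipschitz up to scale, so
\eqref{control} persists for locally small balls, with a uniform constant. Each
fixed disk meets the rescaled copy of $E$ for large $k$, so
\begin{equation}\label{density}
\mu\bigl(\Phi^{-1}B(y,r)\bigr)\le Cr^2\qquad(y\in\RR^2,\ r>0).
\end{equation}

\medskip\noindent\emph{Step 3: The fibers are uniformly finite.}
Let $B$ be a small ball. The level continua that start in $\epsilon B$ cross all
the intermediate spheres. By \eqref{control}, about $\log(1/\epsilon)$ disjoint
annuli in $B$ have mass at least $\osc(\Phi,\epsilon B)^2/C$ each. By
\eqref{density}, we have $\mu(B)\le C\osc(\Phi,B)^2$. So there is a uniform
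$\epsilon>0$ with
\begin{equation}\label{shrink}
\osc(\Phi,\epsilon B)\le\osc(\Phi,B)/10.
\end{equation}

Suppose that $\Phi$ is not locally constant at $x$, and say $\Phi(x)=0$. Let $U$
be a small ball about $x$, let $e(z)=d(z,Z\setminus U)$, and put
\[
\Delta_j=\inf\Bigl\{\frac{d(z,w)}{e(z)}:z\in U,\ |\Phi(z)|\le2^{-j-1},\
|\Phi(w)|\ge2^{-j}\Bigr\}.
\]
These numbers are positive and tend to zero. If $z\in U$ and
$|\Phi(z)|\le2^{-j}$, then $|\Phi|<2^{1-j}$ on $B(z,\Delta_{j-1}e(z))$. So
\eqref{shrink} gives $\Delta_j\ge\epsilon\Delta_{j-1}$ for large $j$. It follows
that $\Delta_j\le\Delta_{j-1}/\epsilon$ for a set of indices $j$ of lower density
at least $1/2$.

For such a $j$, take a nearly minimizing pair $z,w$. On $B(z,3\Delta_je(z))$, the
function $|\Phi|$ takes all values in $[2^{-j-1},2^{-j}]$. Cover the part of this
ball where it takes these values by boundedly many balls of radius
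$\Delta_{j-1}e(z)/4$ centered in that part. One of them has oscillation at least
$2^{-j}/C$, and $|\Phi|<2^{1-j}$ on its double. By \eqref{control},
\[
\mu\bigl(U\cap\{|\Phi|<2^{1-j}\}\bigr)\ge4^{-j}/C.
\]
If a fiber contains $m$ such points $x$, choose the balls $U$ disjoint. Some $j$
works for at least $m/3$ of them, so $m\le C$ by \eqref{density}. Thus every
fiber has finite frontier. No finite set separates $Z$, so the fibers have empty
interior, and each has at most $C$ points.

\medskip\noindent\emph{Step 4: A disk.}
Since the fibers are finite, every point $x$ has arbitrarily small neighborhoods
$V$ with $\Phi(x)\notin\Phi(\partial V)$. For a small closed rectangle $\Sigma$
about $\Phi(x)$, the set $W=V\cap\Phi^{-1}\Sigma$ is compact. Since both
coordinates are ruled, we have the following property.
\begin{quote}
$(*)$ If $J\subset\Sigma$ is a horizontal or vertical segment, then every point
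of $W$ over $J$ is joined, by a continuum in $W$ over $J$, to a point over an
endpoint of $J$.
\end{quote}
In particular, $\Phi(W)$ contains a horizontal segment, and it contains a
vertical segment from each point of that segment to the top or bottom of
$\Sigma$. By Baire's theorem, $\Phi(W)$ has interior.

The fiber in $W$ depends upper semicontinuously on the point of this interior,
hence continuously at the points of a residual set $\mathcal R$. Take a point of
$\mathcal R$ whose fiber has maximal cardinality, and surround the points of this
fiber by disjoint neighborhoods. Every nearby fiber meets all of them. So, after
changing $W$ and $\Sigma$, we may assume that $\Phi\colon W\to\Sigma$ is onto and
that the fibers over $\mathcal R$ are single points.

Say that a segment \emph{lifts} if it is the image of a continuum in $W$. This is
a closed condition, and it passes to subsegments. By $(*)$, the left half or the
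right half of each horizontal line of $\Sigma$ lifts. By Baire's theorem, we can
shrink $\Sigma$ so that all horizontal segments lift, and shrink it again so that
all vertical segments lift.

Let $\Sigma'\subset\Sigma$ be a rectangle with corners in $\mathcal R$. The lifts
of its sides join the four points over the corners, so its preimage is connected
by $(*)$. By the Kuratowski--Ulam theorem, such rectangles form a neighborhood
basis at each interior point of $\Sigma$. The fibers over these points are
therefore connected, and hence are single points. So $\Phi$ is a homeomorphism
over a smaller closed rectangle. \qed

\section{Quasi-isometries of $M_\phi$}\label{qisec}

\subsection{Boundaries without local cut points}

The quasi-isometry group of a nonelementary hyperbolic group is the group of
quasisymmetric homeomorphisms of its boundary \cite{Pa}.

\begin{thm}\label{uniform}
Let $G$ be a one-ended hyperbolic group whose boundary $Z$ has no local cut
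points, has topological dimension one, and has conformal dimension at most two.
Then the group $\mathcal L$ of all quasisymmetries of $Z$ is uniformly
quasi-M\"obius, and it is locally compact and totally disconnected in the uniform
topology. Every finitely generated group quasi-isometric to $G$ maps with finite
kernel onto a cocompact lattice in $\mathcal L$.
\end{thm}

\begin{proof}
We keep the metric $d$ of Section~\ref{ruledsec}. By Proposition~\ref{plane},
there is a $p>2$ such that every ruled function of finite $p$-energy on a ball is
constant. Choose an Ahlfors $P$-regular metric $d'$ quasisymmetric to $d$, with
$P<p$. As before, we may assume that its balls $B'(y,s)$ are connected.

Call a family of $d$-balls \emph{separated} if their quadruples are disjoint. For
$f\in\mathcal L$, let $N(f)$ be the supremum, over all $y$ and $s$, of the
cardinality of a separated family of balls whose images meet both $B'(y,s)$ and
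the complement of $B'(y,2s)$. This number is finite. Indeed, by quasisymmetry the
images of the quadruples contain disjoint balls centered in $B'(y,s)$ with radii
comparable to $s$.

We claim that $N$ is bounded on $\mathcal L$. Suppose that $N=N(f)$ is very
large, and let $y$, $s$ and $B_1,\dots,B_N$ realize it. Let $v$ be the function
$d'(y,f(\cdot))/s$, truncated to take values in $[1,2]$. The ball $B'(y,2s)$ is
covered by $C2^{jP}$ balls of radius $2^{-j}s/5$. Hence any separated family has
at most $CN2^{jP}$ members on which $v$ oscillates by at least $2^{-j}$, and so
\[
\sum_B\osc(v,B)^p\le CN
\]
for every separated family. Therefore, for at least half of the indices $i$, this
sum is at most $C$ for all separated families with quadruples in $4B_i$.

Given $\epsilon>0$, cover the closure of $B'(y,2s)$ by $C\epsilon^{-P}$ continua
of diameter at most $\epsilon s$. At most $C\epsilon^{-P}$ of the balls $4B_i$
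contain the entire preimage of one of these continua. For any other $i$, every
point of $4B_i$ is joined to the complement of $4B_i$ by a continuum on which $v$
oscillates by at most $\epsilon$. (For a point that maps outside $B'(y,2s)$,
first follow a component of the complement of that ball to its frontier.)

Now let $N\to\infty$ and $\epsilon\to0$, and choose an index $i$ with both
properties each time. We have $\osc(v,B_i)=1$. The resulting functions are
asymptotically equicontinuous at the scale of $B_i$. Indeed, a definite
oscillation on a tiny ball in $2B_i$ is carried by the continua above to all the
intermediate spheres. This gives a large separated family of balls with definite
oscillation, contrary to the bound on the sum. By chaining, we can pass to a ball
well inside $2B_i$ on which $v$ has definite oscillation. Zooming and taking a
limit, we obtain a nonconstant ruled function of finite $p$-energy on a ball.
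This contradiction proves the claim.

Next, suppose that each $f_k\in\mathcal L$ sends some triple in a fixed compact
set of distinct triples to another such triple. We show that the $f_k$ are
equicontinuous. If not, there are balls shrinking to a point $x$ whose images
have diameter bounded below. For fixed small $\rho$ and large $k$, the image of
the sphere of radius $\rho$ about $x$ separates two sets of definite diameter. By
annular connectivity of the target, this image has diameter bounded below
independently of $\rho$. By annular connectivity of the source and chaining, the
same holds for the image of some ball of radius $\rho/C$ at distance
$\asymp\rho$ from $x$. Using many widely spaced values of $\rho$ and the
pigeonhole principle, we get $N(f_k)\to\infty$, a contradiction.

The inverses are equicontinuous for the same reason. Since $G$ is uniformly
quasi-M\"obius and cocompact on triples, normalizing three points of a quadruple
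on both sides shows that $\mathcal L$ is uniformly quasi-M\"obius. Thus
$\mathcal L$ is locally compact, and it acts properly and cocompactly on triples.
A group quasi-isometric to $G$ is hyperbolic and acts on $Z$ by quasisymmetries,
properly discontinuously and cocompactly on triples. So it maps with finite
kernel onto a cocompact lattice.

In particular, $\mathcal L$ is a hyperbolic locally compact group that acts
faithfully and without a fixed point on its boundary $Z$. By
\cite[Proposition 5.10]{CCMT}, it is totally disconnected or a rank one Lie
group. In the second case $Z$ would be a sphere, which the hypotheses exclude.
\end{proof}

\subsection{Passing between lattices}

The next proposition closes up a free group in a different lattice by means of an
invariant measure, an idea that appears in \cite{Bo}.

\begin{prop}\label{transfer}
Let $G=M_\phi$ be hyperbolic, and let $G$ and $H$ be cocompact lattices in a
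totally disconnected locally compact group $\mathcal L$. Then $H$ acts properly
and cocompactly on a CAT(0) cube complex.
\end{prop}

\begin{proof}
The group $\mathcal L$ acts properly and cocompactly on a connected locally
finite graph, and hence on a simply connected Rips complex $Y$. Fix a vertex $o$.
By \cite{BW}, it suffices to separate any two points $x\ne y$ of
$\partial_\infty Y$ by a wall for $H$. Theorem~\ref{hw} gives a wall for $G$ in
$Y$ that separates them and whose group $K$ is free. The edges between its sides
form a mod $2$ cocycle $z=\sum_{k\in K}kz_0$, where $z_0$ has finite support.

Let $U<\mathcal L$ be a compact open subgroup that fixes $o$ and $z_0$, and is so
small that $H$ acts freely on $\mathcal L/U$. The finitely many $U$-orbits in
$H\backslash\mathcal L$ then have equal invariant measure. For each basis element
$s$ of $K$, the measures of the sets $Os\cap O'$, where $O$ and $O'$ are orbits,
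form a multiple of a doubly stochastic matrix. So there is a permutation
$O\mapsto O'$ with $Os\cap O'\ne\emptyset$ for all $O$. Lifting these
permutations, we obtain an $H$-equivariant right action of $K$ on $\mathcal L/U$
with $(lU)\cdot s\subset lUsU$.

Write $U\cdot k=l_kU$. The stabilizer $K'<K$ of the orbit $HU$ has finite index,
and there is a homomorphism $\theta\colon K'\to H$ with
$l_{k'k}U=\theta(k')l_kU$. Given $R$, if $U$ is small enough, then $l_{kh}$
agrees with $l_kh$ on the ball of radius $R$ about $o$ for all $k\in K$ and all
$h\in K$ of length at most $R$.

Thus, on each ball of radius $R$ in $K$, the map $k\mapsto l_ko$ is an isometric
copy of the orbit map. By the local-to-global principle for quasigeodesics, it is
a quasi-isometric embedding for large $R$, with constants independent of $R$. So
$\theta(K')$ is quasiconvex. The cochain $z'=\sum_kl_kz_0$ is locally a translate
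of $z$, hence is a cocycle. It is $\theta(K')$-invariant and has finitely many
orbits of edges in its support. Since $Y$ is simply connected, $z'$ defines a
wall for $H$, whose group has index at most two in $\theta(K')$.

As $R\to\infty$, the cocycles $z'$ agree with $z$ on larger and larger balls
about $o$, and their supports are uniformly quasiconvex. A geodesic from $x$ to
$y$ leaves every neighborhood of the support of $z$ in both directions. For large
$R$ it therefore diverges from the support of $z'$ as well, and it crosses $z$
and $z'$ in the same edges. So the new wall separates $x$ from $y$.
\end{proof}

\subsection{Summary}

It remains to treat splittings over $\ZZ$ and to recover a fibration.

\begin{thm}\label{main}
Let $M_\phi$ be hyperbolic, and let $H$ be a finitely generated group
quasi-isometric to $M_\phi$.
\begin{enumerate}
\item A subgroup of finite index in $H$ is the mapping torus of an atoroidal
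automorphism of a finitely generated free group.
\item If $M_\phi$ does not split over $\ZZ$, then its quasi-isometry group is
totally disconnected and locally compact, and $H$ maps with finite kernel onto a
cocompact lattice in it.
\end{enumerate}
\end{thm}

\begin{proof}
The group $G=M_\phi$ is torsion-free, one-ended and not Fuchsian, and its
boundary is one-dimensional \cite{BM}. If $G$ does not split over $\ZZ$, then the
boundary has no local cut points \cite{Bw}. So (2) follows from
Theorems~\ref{confdim} and~\ref{uniform}.

We show by induction on the rank of $F$ that $H$ is virtually compact special. If
$G$ does not split over $\ZZ$, this follows from (2), Proposition~\ref{transfer}
and Agol's theorem \cite{Ag}.

Otherwise, $G$ has a nontrivial JSJ splitting over two-ended groups in the sense
of Bowditch \cite{Bw}. This splitting is determined by the topology of the
boundary and has quasiconvex vertex groups. So $H$ also splits over two-ended
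groups, and each of its vertex groups is quasi-isometric to a vertex group $G_v$
of $G$. As in \cite[Section 1]{Br2}, $F$ acts on the Bass--Serre tree of $G$ with
finite quotient and trivial edge stabilizers. Hence $G_v=F_v\rtimes\ZZ$ for a
proper free factor $F_v$ of $F$, and $G_v$ is cyclic or a hyperbolic mapping
torus with fiber of smaller rank. By induction, the vertex groups of $H$ are
virtually compact special. By Wise's quasiconvex hierarchy theorem \cite{Wi} (see
also \cite[Theorem 10.2]{Ag}), so is $H$.

Let $H_0<H$ be a compact special subgroup of finite index. It is torsion-free and
virtually RFRS, and it has cohomological dimension two by \cite{BM}. Its
$\ell^2$-Betti numbers vanish, because those of $G$ do and vanishing is a
quasi-isometry invariant \cite{Sa}. By \cite{Fi}, which extends \cite{Ki}, a
subgroup of finite index maps onto $\ZZ$ with kernel of type
$\mathrm{FP}_2(\mathbb Q)$. This kernel is finitely generated, and it has
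rational cohomological dimension one by \cite{Fe}. Being torsion-free, it is free
\cite{Du}. The monodromy is atoroidal because $H$ is hyperbolic.
\end{proof}

\section{Examples}\label{exsec}

\begin{ex}
Part (2) of Theorem~\ref{main} can fail when $M_\phi$ splits. If $\phi_1$ and
$\phi_2$ are atoroidal, then so is $\phi=\phi_1*\phi_2$ \cite{Br2}, and $M_\phi$
is the amalgam of the two mapping tori along the stable letter $t$. Conjugating
the second factor by $t^n$ gives quasisymmetries that fix the limit set of the
first factor pointwise and are not equicontinuous. Hence the quasi-isometry group
does not act properly on triples.
\end{ex}

\begin{ex}
The group in part (2) need not be discrete. Let $\Gamma$ be the graph product
over a hexagon whose vertex groups are alternately $\ZZ/4$ and $\ZZ/6$. It is a
cocompact lattice in the nondiscrete automorphism group of a Fuchsian building,
and
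\[
\chi(\Gamma)=1-3\cdot\tfrac34-3\cdot\tfrac56+6\cdot\tfrac34\cdot\tfrac56=0.
\]
Its $\ell^2$-cohomology is concentrated in at most one degree \cite{DDJO}, so it
vanishes. By the last paragraph of the proof of Theorem~\ref{main}, $\Gamma$ is
virtually a hyperbolic $M_\phi$. The boundary is the Menger curve, so this
$M_\phi$ does not split over $\ZZ$.
\end{ex}

\begin{ex}
Closed hyperbolic $3$-manifold groups show that the hypothesis on topological
dimension in Theorem~\ref{uniform} is needed. The group action is needed too. The
double of Merenkov's slit carpet \cite{Me} is one-dimensional and Ahlfors
$2$-regular, but it admits shears of unbounded distortion along the slits. The
coordinate transverse to the slits is a ruled function, and there is no group to
provide a crossing translate.
\end{ex}

\end{document}
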